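# Schoen–Uhlenbeck type theorems for subelliptic harmonic maps and the Dehn function of the target

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study energy minimizing maps from a sub-Riemannian manifold to a closed Riemannian manifold $N$, or to its universal cover, with no curvature assumption. For $Q\ge5$ we prove that minimizers into the universal cover are partially regular on all sources of homogeneous dimension at most $Q$ if and only if the Dehn function of $\pi_1(N)$ is $O(n^{2(Q-2)/(Q-3)})$. Minimizers into $N$ itself are partially regular on all sources if and only if $N$ is simply connected. In particular, there is a nowhere continuous minimizer from a domain in $\mathbb H^1\times\mathbb R$ to the circle. On contact manifolds of dimension at least five, partial regularity holds for every target. Existence theorems for subelliptic harmonic maps follow.

## Introduction

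A sub-Riemannian manifold $(M,H,g_H)$ is a connected manifold with a bracket generating subbundle $H\subset TM$ and a metric $g_H$ on $H$. Given a smooth positive measure $\mu$ on $M$, a map $u$ from $M$ to a Riemannian manifold has the horizontal energy
$$E_H(u)=\frac12\int_M|\nabla^Hu|^2\,d\mu .\tag{0.1}$$
Its critical points are the subelliptic harmonic maps.

These maps were introduced by Jost and Xu [JX], who solved the Dirichlet problem in convex balls, and on CR manifolds by Barletta, Dragomir and Urakawa [BDU]. For nonpositively curved targets, Eells–Sampson type theorems were proved by Chang and Chang [ChC] and Ren and Yang [RY] on CR manifolds, and by Dong [Do] on step-2 manifolds and tense Riemannian foliations. Regularity for CAT(0) targets was studied in [GJL] and [AGJ].

Less is known without convexity. Continuous solutions are smooth [XZ]. Hajłasz and Strzelecki [HS] treated $p$-harmonic maps into spheres at the critical exponent. On Carnot groups, Wang [Wa] proved smoothness under a smallness condition on the rescaled energies and applied it to maps satisfying a stationarity assumption. Partial regularity for unconstrained variational problems was obtained in [CG].

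For general targets, the basic Riemannian result is the theorem of Schoen and Uhlenbeck [SU1]: an energy minimizer is smooth outside a small closed set. Its proofs ([SU1], [HL], [Lu]) build comparison maps by radial extension in the domain, an operation that does not preserve horizontal Sobolev spaces. The purpose of this paper is to decide when the theorem holds for sub-Riemannian sources. The answer depends on the fundamental group of the target.

Throughout, $N$ is a closed connected Riemannian manifold and $\pi:Y\to N$ is a connected Riemannian covering. The main cases are $Y=N$ and the universal cover $Y=\widetilde N$. On a Riemannian source every $W^{1,2}$ map lifts locally [BC], so the two minimization problems are locally the same. Here they differ. We write $\delta_N$ for the Dehn function of $\pi_1(N)$, and $\mathcal H^s$ for Hausdorff measure in the Carnot–Carathéodory distance. For $Q\ge4$ we put
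$$q=q(Q)=\frac{2(Q-2)}{Q-3}.\tag{0.2}$$

The paper is organized as follows. Sections 1 and 2 contain the geometric and analytic background, and §3 concerns fillings of loops in $Y$. In §4 we construct comparison maps and derive a reverse Hölder inequality. In §5 we deduce a small energy regularity theorem, without any monotonicity formula, and obtain the following.

**Theorem A.** *Let $M$ have homogeneous dimension at most $Q$, where $Q\ge 4$, and suppose that $\delta_N(n)=O(n^{q(Q)})$. Then every minimizing map from an open subset of $M$ to $\widetilde N$ is smooth outside a closed set $\Sigma$ with $\mathcal H^{Q-2}(\Sigma)=0$. If $\delta_N(n)=O(n^2)$, compact subsets of $\Sigma$ have Hausdorff dimension less than $Q-2$.*

There is no restriction on the step or the measure, and $H$ need not be equiregular. The quadratic bound holds when $\pi_1(N)$ is finite, hyperbolic, automatic or CAT(0). For some sources no condition on the target is needed.

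**Theorem B.** *Let $H$ be a contact distribution on a manifold of dimension $2n+1\ge5$, with any metric $g_H$, and let $Q=2n+2$. For every $N$ and every covering $Y$, each minimizing map into $Y$ is smooth outside a closed set $\Sigma$ with $\mathcal H^{Q-2}(\Sigma)=0$.*

This covers energy minimizing pseudoharmonic maps on all strictly pseudoconvex CR manifolds of dimension at least five. Both theorems lead to existence results.

**Theorem C.** *Let $M$ be compact, and let $M$ and $N$ be as in Theorem A or Theorem B. For every smooth $\varphi:M\to N$ there is a weakly subelliptic harmonic map $f:M\to N$, smooth outside a closed set $\Sigma$ with $\mathcal H^{Q-2}(\Sigma)=0$, such that:*

1. *$f\circ c$ is freely homotopic to $\varphi\circ c$ for every loop $c$ in $M\setminus\Sigma$;*
2. *$E_H(f)\le E_H(\psi)$ for every smooth $\psi$ homotopic to $\varphi$.*

In §6 we prove the converse of Theorem A. For an integer $Q\ge5$, let $M_Q$ be $\mathbb R^4$ with Lebesgue measure and the orthonormal horizontal frame
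$$X_1=\partial_x,\qquad X_2=\partial_y+x^{Q-4}\partial_z,\qquad X_3=\partial_w.\tag{0.3}$$
Its homogeneous dimension is at most $Q$, and $M_5=\mathbb H^1\times\mathbb R$.

**Theorem D.** *Let $Q\ge5$. Suppose that $Y$ is not simply connected, or that $Y=\widetilde N$ and $\delta_N(n)$ is not $O(n^{q(Q)})$. Then there is a minimizing map from $\Omega=(-1,1)^3\times(0,1)\subset M_Q$ to $Y$ which is discontinuous at every point of $\Omega\cap\{x=0\}$, a set of positive $\mathcal H^{Q-1}$ measure. If $Q=5$, it is discontinuous at every point of $\Omega$.*

Thus the hypothesis of Theorem A is necessary and sufficient for each $Q\ge5$, including the endpoint exponent. Letting $Q$ vary, we obtain two criteria for partial regularity on *all* sub-Riemannian manifolds:

- For minimizers into $N$, it holds exactly when $N$ is simply connected.
- For minimizers into $\widetilde N$, it holds exactly when $\delta_N(n)=O(n^{2+\epsilon})$ for every $\epsilon>0$.

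For example, on $\mathbb H^1\times\mathbb R$ minimizers into the universal cover of a Nil 3-manifold (cubic Dehn function) are partially regular. Those into the universal cover of a Sol 3-manifold (exponential Dehn function) can be nowhere continuous.

The exponent has a simple explanation. A vortex around a horizontal curve in $\mathbb H^1$ has finite energy. In $M_Q$, a vortex ring of size $r$ that winds around a loop of length $L$ has energy about $L^2r^{Q-3}$. Removing it along the $w$-direction costs about $r^{Q-2}\delta_N(L)$. These two quantities balance at (0.2).

Several ideas come from earlier work. Averaging over singular projections goes back to Federer and Fleming [FF]. Hardt, Kinderlehrer and Lin [HKL] used it to prove reverse Hölder inequalities for compact simply connected targets, and their argument adapts to our sources in that case. Bethuel [Be] found analytic obstructions to extension when $\pi_1(N)$ is infinite. Quadratic isoperimetric inequalities give regularity on two-dimensional domains [Mo], [LW]. The rigidity used in §6 is a quantitative form of the homotopy invariance in [Wh].

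We do not obtain the bound $\dim\Sigma\le Q-3$ suggested by the Riemannian case. Contact 3-manifolds are covered only by Theorem A, with $q=4$.

## 1. Sub-Riemannian geometry

Let $H^{(j)}_x$ be the span at $x$ of the brackets of length at most $j$ of sections of $H$, with $H^{(0)}_x=0$. Put
$$Q(x)=\sum_{j\ge1} j\,\big(\dim H_x^{(j)}-\dim H_x^{(j-1)}\big).$$
We say that $M$ has *homogeneous dimension at most $Q$* if $Q(x)\le Q$ everywhere. We denote the Carnot–Carathéodory distance by $d$ and its open balls by $B(x,r)$. The concentric dilate of a ball $B$ is $\lambda B$, and $(F)_B=\mu(B)^{-1}\int_BF\,d\mu$.

All estimates are local. Balls have centers in a fixed compact set and radii at most a small $r_0$. Constants $c,C$ may depend on this set, on $(H,g_H,\mu)$ and on $N$, but not on the ball or the map.

**Lemma 1.1.** *If $M$ has homogeneous dimension at most $Q$, then*
$$\mu(B(x,s))\ge c\,(s/r)^Q\mu(B(x,r)),\qquad 0<s\le r\le r_0.\tag{1.1}$$

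*Proof.* By [NSW], $\mu(B(x,r))$ is comparable to a finite sum $\sum_Ia_I(x)r^{d(I)}$. Here $I$ runs over $(\dim M)$-tuples of brackets of a local frame, $a_I$ is the absolute value of their determinant, and $d(I)$ is the sum of their lengths. At each $x$ some $I$ with $d(I)=Q(x)$ has $a_I(x)>0$. On a compact set, the terms with $d(I)\le Q$ therefore add up to at least $cr^Q$, and dominate the others. This gives (1.1). ∎

In particular $\mu$ is locally doubling and $\mu(B(x,s))\ge cs^Q$.

**Example 1.1.** A Carnot group is *Lipschitz 1-connected* if every $L$-Lipschitz loop extends to a $CL$-Lipschitz disc, both measured with $d$. The Heisenberg groups $\mathbb H^n$, $n\ge2$, have this property (see [WY]). By Darboux's theorem, a contact distribution in dimension $2n+1$ is locally diffeomorphic to that of $\mathbb H^n$.

**Example 1.2.** Let $k=Q-4\ge1$ and consider $X_1,X_2$ from (0.3) on $\mathbb R^3$. They are invariant under translations in $y$ and $z$. They are homogeneous under the dilations $(rx,ry,r^{k+1}z)$, which have Jacobian $r^{Q-1}$. For $k=1$ they are left invariant for the law
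$$(a,b,c)\cdot(x,y,z)=(a+x,\ b+y,\ c+z+ay),$$
which defines $\mathbb H^1$. For $k\ge2$, the map $(x,y,z)\mapsto(x^k,y,z)$ identifies their span on $\{x>0\}$ with the horizontal distribution of $\mathbb H^1$.

The homogeneous dimension of $M_Q$ is $Q$ on $\{x=0\}$ and $5$ elsewhere. A ball of radius $r$ centered on $\{x=0\}$ meets this hyperplane in Euclidean volume $Cr^{Q-1}$. So open subsets of the hyperplane have positive $\mathcal H^{Q-1}$ measure.

## 2. Sobolev maps and hypoelliptic estimates

We write $W^{1,2}$ for the space of $L^2$ functions with horizontal gradient in $L^2$. Smooth functions are locally dense in it. A locally Lipschitz function satisfies $|\nabla^H\phi|\le C\operatorname{Lip}\phi$ a.e., where $\operatorname{Lip}$ is the pointwise upper Lipschitz constant [GN]. On a ball $B$ of radius $r$, Jerison's inequality [Je] states that
$$(|\phi-(\phi)_B|^p)_B\le Cr^p(|\nabla^H\phi|^p)_B,\qquad p=1,2.\tag{2.1}$$
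It implies local Rellich compactness, and $\int_B\phi^2\le Cr^2\int_B|\nabla^H\phi|^2$ for $\phi\in W_0^{1,2}(B)$; see [HK].

We use the following linear theory for $\Delta_H=\operatorname{div}_\mu\nabla^H$. Let $S_k^p$ be the space of functions with horizontal derivatives up to order $k$ locally in $L^p$.

**Theorem 2.1** ([NSW], [Sá], [DG], [RS]).

1. *If $\Delta_Hh=0$ in $B$, then $h$ is smooth and $\sup_{B/2}|\nabla^Hh|^2\le C(|\nabla^Hh|^2)_B$.*
2. *Locally $\Delta_H$ has a fundamental solution with $|\nabla^H_x\Gamma(x,y)|\le C\,d(x,y)/\mu(B(x,d(x,y)))$.*
3. *If $1<p<\infty$, $\phi\in L^p_{loc}$ and $\Delta_H\phi\in S_k^p$, then $\phi\in S^p_{k+2}$. Moreover $\bigcap_kS_k^p=C^\infty$.*

Embed $N$ and $Y$ isometrically as closed submanifolds of some $\mathbb R^\nu$ [Mü]. The space $W^{1,2}(\Omega,Y)$ consists of the maps in $W^{1,2}(\Omega,\mathbb R^\nu)$ with values in $Y$ a.e. For such a map $u$ we set
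$$g=|\nabla^Hu|,\qquad \Theta(x,r)=r^2(g^2)_{B(x,r)}.$$

**Lemma 2.2.** *For $p=1,2$ and a ball $B$ of radius $r$ with $5B\subset\Omega$,*
$$\frac1{\mu(B)^2}\int_B\int_B d_Y(u(x),u(x'))^p\,d\mu\,d\mu\le Cr^p(g^p)_{5B}.\tag{2.2}$$

*Proof.* If $\psi:Y\to\mathbb R$ is 1-Lipschitz with compact support, then $|\nabla^H(\psi\circ u)|\le g$. Telescoping (2.1) gives, for $x,x'\in B$ outside a null set,
$$|\psi(u(x))-\psi(u(x'))|\le C\big(I(x)+I(x')\big),\qquad I(x)=\sum_{j\ge0}2^{-j}r\,(g)_{B(x,2^{2-j}r)}.$$
Countably many such $\psi$ determine $d_Y$, so the same bound holds for $d_Y(u(x),u(x'))$. Finally, $(I^p)_B\le Cr^p(g^p)_{5B}$ by Fubini's theorem and doubling. ∎

By (2.2) and a cutoff argument, the chain rule holds for all $d_Y$-Lipschitz maps defined on $Y$. In particular $W^{1,2}_{loc}(\Omega,Y)$ does not depend on the embedding.

**Definition 2.1.** A map $u\in W^{1,2}_{loc}(\Omega,Y)$ is *minimizing* if $E_H(u;\Omega')\le E_H(v;\Omega')$ whenever $\Omega'\Subset\Omega$ is open and $v\in W^{1,2}(\Omega',Y)$ equals $u$ outside a compact subset of $\Omega'$.

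Let $\Pi$ be the nearest point projection onto $N$, and let $f=\pi\circ u$. The variations $\Pi(f+s\zeta)$, with $\zeta\in C_c^\infty(\Omega,\mathbb R^\nu)$, lift to variations of $u$. Hence a minimizer satisfies, in the weak sense,
$$\Delta_Hf^a=\Pi^a_{bc}(f)\langle\nabla^Hf^b,\nabla^Hf^c\rangle,\qquad\text{so that}\qquad|\Delta_Hf|\le Cg^2.\tag{2.3}$$

## 3. Fillings of loops in the target

For a rectifiable loop $\gamma$ in $Y$, let $\ell(\gamma)$ be its length. Let $A(\gamma)$ be the infimum of the areas of Lipschitz discs bounded by its constant speed parametrization, with $A(\gamma)=\infty$ if $\gamma$ is not contractible. This number is unchanged if we precompose $\gamma$ with a Lipschitz map of degree one, or attach a path traversed back and forth. There is $\ell_0>0$ such that $A(\gamma)\le C\ell(\gamma)^2$ whenever $\ell(\gamma)\le\ell_0$.

Fix a finite presentation of $\pi_1(N)$. The Dehn function $\delta_N(n)$ is the least number of conjugates of relators and their inverses that suffices to express any trivial word of length at most $n$. By the filling theorem [Br], $A$ is bounded on loops of bounded length in $\widetilde N$. Moreover, for $p\ge2$, we have $\delta_N(n)=O(n^p)$ if and only if
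$$A(\gamma)\le C\big(\ell(\gamma)^2+\ell(\gamma)^p\big)\quad\text{for all loops in }\widetilde N.\tag{3.1}$$

Let $\mathbb D$ be the closed unit disc. The first lemma is well known; compare [LWY].

**Lemma 3.1.** *If $Z\in W^{1,2}(\mathbb D,Y)$ has trace $\gamma\in W^{1,2}(S^1,Y)$, then $A(\gamma)\le\operatorname{Area}(Z)$.*

*Proof.* Extend $Z$ by $\gamma(z/|z|)$, which adds no area. Mollify $\pi\circ Z$ and project to $N$. In dimension two this gives smooth maps converging in $W^{1,2}$ on $2\mathbb D$ [SU2], so their areas converge. Their boundary loops have bounded length and converge uniformly to $\pi\circ\gamma$. Geodesic homotopies of area $o(1)$ join these loops to Lipschitz parametrizations of $\pi\circ\gamma$. Lift the resulting discs to $Y$. ∎

Next we convert area into energy, keeping the boundary parametrization. This is a variant of Morrey's conformal reparametrization.

**Lemma 3.2.** *Every contractible $L$-Lipschitz loop $\gamma:S^1\to Y$ has a Lipschitz extension $F:\mathbb D\to Y$ with $\int_{\mathbb D}|dF|^2\le C(L^2+A(\gamma))$.*

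*Proof.* We may assume $L>0$. We may also assume $\gamma$ smooth, since a $CL$-Lipschitz geodesic homotopy joins it to a nearby smooth $2L$-Lipschitz loop. Choose a smooth disc $F_0$ of area at most $A(\gamma)+L^2$, with $F_0(z)=\gamma(z/|z|)$ for $|z|\ge1/4$.

Let $h$ be the metric of $Y$. Let $\chi$ be a smooth cutoff equal to $0$ for $|z|\le1/4$ and to $1$ for $|z|\ge1/2$. For small $\epsilon>0$, the metric
$$\mathbf g=(1-\chi)(F_0^*h+\epsilon|dz|^2)+16L^2\chi\,|dz|^2$$
satisfies $\mathbf g\ge F_0^*h$ and has area at most $C(L^2+A(\gamma))$. Take an orientation preserving conformal diffeomorphism $\Phi:(\mathbb D,\mathbf g)\to\mathbb D$ with $\Phi(0)=0$. By conformal invariance,
$$\int_{\mathbb D}|d(F_0\circ\Phi^{-1})|^2\le2\operatorname{Area}(\mathbf g).$$

On $1/2<|z|<1$ the map $\Phi$ is holomorphic. There $-\log|\Phi|$ is positive and harmonic, vanishes on $S^1$, and has mean $-\log s$ on $|z|=s$. By Harnack's inequality on $|z|=3/4$ and the maximum principle, it is comparable to $-\log|z|$ for $|z|\ge3/4$. Hence $C^{-1}\le|\Phi'|\le C$ on $S^1$. The radial extension $\Phi_0$ of $\Phi|_{S^1}$ is therefore $C$-bi-Lipschitz, and $F=F_0\circ\Phi^{-1}\circ\Phi_0$ is the required map. ∎

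Randomizing turns this integral bound into a pointwise one. We write $\mathbb E$ for expectation.

**Lemma 3.3.** *Let $\gamma$ be as above and let $b$ be uniformly distributed in $\frac18\mathbb D$. There are Lipschitz extensions $F_b:\mathbb D\to Y$ of $\gamma$ such that, for every $z\in\mathbb D$,*
$$\mathbb E\big[\operatorname{Lip}F_b(z)^2+|F_b(z)-\gamma(1)|^2\big]\le C(L^2+A(\gamma)).$$

*Proof.* Rescale the map of Lemma 3.2 to $\frac18\mathbb D$ and extend it by $\gamma(z/|z|)$. Call the result $F$. By the Euclidean Poincaré inequality,
$$\int_{\mathbb D}\big(|dF|^2+|F-\gamma(1)|^2\big)\le C(L^2+A(\gamma)).$$
Put $F_b(z)=F(z+\chi(z)b)$, where now $\chi=1$ for $|z|\le1/2$ and $\chi=0$ for $|z|\ge3/4$. If $|z|\le1/2$, the expectation is bounded by a multiple of the last integral. If $|z|>1/2$, then $|z+\chi(z)b|>3/8$, and in that region $F(z)=\gamma(z/|z|)$ is $CL$-Lipschitz. ∎

## 4. Comparison maps and a reverse Hölder inequality

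### 4.1 Comparison maps

Let $B_0=B(x_0,2r)$ and $u\in W^{1,2}(B_0,Y)$. Fix a constant $\kappa\ge200$ and write $B^*=\kappa B$. For each $j\ge0$, fix a maximal $2^{-j}r$-separated set $\mathcal N_j\subset B_0$. For $\rho\in[r,2r)$ put $U=B(x_0,\rho)$ and $t(x)=\rho-d(x,x_0)$. Define the Whitney family
$$\mathcal W_\rho=\{B(z,s):\ s=2^{-j}r,\ z\in\mathcal N_j,\ 2\kappa s\le t(z)\le8\kappa s\},$$
and enumerate it as $B_i$, with radii $r_i$.

These balls cover $U$: given $x\in U$, choose $s$ with $3\kappa s\le t(x)<6\kappa s$. On $B_i^*$ we have $\kappa r_i\le t\le9\kappa r_i$. Hence the balls $B_i^*$ lie in $U$ and have bounded overlap, and $r_j\le8r_i$ whenever $B_i^*$ meets $B_j^*$. If $2B_i$ meets $2B_j$, then $2B_j\subset34B_i$.

Let $\mathcal K$ be the 2-skeleton of the nerve of $\{2B_i\}$, realized in $\ell^2$ by barycentric coordinates. Each vertex lies in a bounded number of simplices. Suppose we are given points $y_i\in Y$ with
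$$\sum_ir_i^{-2}\int_{2B_i}|u-y_i|^2d\mu<\infty.\tag{4.1}$$
Suppose also that each edge $\sigma$ of $\mathcal K$ is assigned a constant speed path $\gamma_\sigma$ joining the corresponding points. Each triangle $\sigma$ then determines a loop $\gamma_\sigma$. Define
$$e_i=\sum_{\text{edges }\sigma\ni i}\ell(\gamma_\sigma)^2+\sum_{\text{triangles }\sigma\ni i}\big(\ell(\gamma_\sigma)^2+A(\gamma_\sigma)\big).$$

**Proposition 4.1.** *If $\sum_i\mu(B_i)r_i^{-2}e_i<\infty$, there is $v\in W^{1,2}(B_0,Y)$ with $v=u$ outside $U$ and*
$$\int_U|\nabla^Hv|^2d\mu\le C\sum_i\mu(B_i)r_i^{-2}e_i.\tag{4.2}$$

*Proof.* We construct random maps $U\to\mathcal K\to Y$.

*The map into $Y$.* Identify each triangle with $\mathbb D$ by a fixed bi-Lipschitz map. Using the given paths on the edges and Lemma 3.3 on the triangles, we get a locally Lipschitz map $F_b:\mathcal K\to Y$. If the $i$-th coordinate of $z\in\mathcal K$ is positive, then every simplex containing $z$ contains $i$. Thus
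$$\mathbb E_b\big[\operatorname{Lip}F_b(z)^2+|F_b(z)-y_i|^2\big]\le Ce_i.\tag{4.3}$$

*The map into $\mathcal K$.* Let $\phi_i:M\to[0,1]$ be $r_i^{-1}$-Lipschitz, equal to $1$ on $B_i$ and to $0$ outside $2B_i$. Let $\xi_i$ be uniformly distributed in $[1,2]$, independent of each other and of $b$. Put $s_i=\xi_i\phi_i$. Let $s_{(1)}(x)\ge s_{(2)}(x)\ge\cdots$ be the decreasing rearrangement of the numbers $s_i(x)$, and let $\omega=s_{(1)}-s_{(4)}$. Where $\omega>0$, define
$$\Psi_i=\frac{(s_i-s_{(4)})_+}{\sum_j(s_j-s_{(4)})_+}.$$
At most three coordinates are nonzero, so $\Psi$ takes values in $\mathcal K$. The denominator is at least $\omega$. Therefore
$$\operatorname{Lip}\omega\le C/t,\qquad\operatorname{Lip}\Psi\le C/(t\omega).\tag{4.4}$$

Fix $x\in U$, and note that $s_{(1)}(x)\ge1$. If $\omega(x)<\epsilon\le1/2$, then four of the boundedly many nonzero numbers $s_i(x)$ exceed $1/2$ and lie within $\epsilon$ of each other. For these indices $\phi_i(x)\ge1/4$, so the independent variables $s_i(x)$ have densities at most $4$. Hence
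$$\mathbb P(\omega(x)<\epsilon)\le C\epsilon^3,\qquad\text{and so}\qquad\mathbb E\,\omega(x)^{-2}\le C.\tag{4.5}$$

*The composition.* Set $v=F_b\circ\Psi$ on $\{\omega>0\}$. By (4.3)–(4.5) and independence, for a.e. $x\in U$,
$$\mathbb E\operatorname{Lip}v(x)^2\le C\sum_{i:\,x\in2B_i}r_i^{-2}e_i,\qquad \mathbb E|v(x)-u(x)|^2\le C\sum_{i:\,x\in2B_i}\big(e_i+|u(x)-y_i|^2\big).$$
We may thus fix a realization for which $\int_U(\operatorname{Lip}v)^2$ is bounded by the right side of (4.2), and for which $\omega^{-1}$ and $|v-u|/t$ belong to $L^2(U)$.

Let $\chi$ be a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The map $v$ is locally bounded in $U$. Also
$$|\nabla^H\chi(\omega/\epsilon)|\le C(t\omega)^{-1}1_{\{\omega<2\epsilon\}}\to0\quad\text{in }L^2_{loc}(U).$$
So the locally Lipschitz maps $\chi(\omega/\epsilon)v$ converge to $v$ in $W^{1,2}_{loc}(U)$.

Similarly, since $|v-u|/t\in L^2(U)$, the compactly supported maps $\chi(t/\epsilon)(v-u)$ converge to $v-u$ in $W^{1,2}(U)$. Extending $v$ by $u$ therefore gives a map in $W^{1,2}(B_0,Y)$. ∎

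We apply this under either of two hypotheses.

**(I)** $M$ has homogeneous dimension at most $Q$, where $Q\ge4$; $Y=\widetilde N$; and $\delta_N(n)=O(n^{q(Q)})$.

**(II)** $H$ is locally diffeomorphic to the horizontal distribution of a Lipschitz 1-connected Carnot group of homogeneous dimension $Q$; $Y$ is arbitrary.

**Proposition 4.2.** *Assume (I) or (II). For every $\eta>0$ there are $\varepsilon_\eta>0$ and $C_\eta$ such that, if $u$ is minimizing in $B_0$ and $\Theta(x_0,2r)\le\varepsilon_\eta$, then*
$$(g^2)_{B(x_0,r)}\le\eta\,(g^2)_{B_0}+C_\eta\,(g)_{B_0}^2.\tag{4.6}$$
*If $Y=\widetilde N$ and $\delta_N(n)=O(n^2)$, the smallness assumption is unnecessary.*

The two cases start in the same way. By minimality and Proposition 4.1, any choice of $\rho$, points and paths as above gives
$$\int_{B(x_0,r)}g^2\le C\sum_i\mu(B_i)r_i^{-2}e_i.\tag{4.7}$$
Apply the one-dimensional maximal inequality to the image of $g^2\mu|_{B_0}$ under $d(\cdot,x_0)$. This gives a set $\mathcal G\subset[r,2r)$ with $|\mathcal G|\ge r/2$ such that
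$$\int_{\{0<t<s\}}g^2\le C\,\frac sr\int_{B_0}g^2\qquad\text{for all }\rho\in\mathcal G,\ s>0.\tag{4.8}$$

Fix an integer $J$. Call $B_i$ *small* if $r_i\le2^{-J}r$, and *large* otherwise. Put $a_i=(g)_{B_i^*}$. There are at most $C_J$ large balls, and for $\rho\in\mathcal G$,
$$\sum_{\text{small}}\int_{B_i^*}g^2\le C2^{-J}\int_{B_0}g^2,\qquad a_i\le C_J(g)_{B_0}\ \text{ for large }B_i.\tag{4.9}$$

### 4.2 Proof of Proposition 4.2 under (I)

By (2.2) and Chebyshev's inequality, there are points $y_i$ with
$$(d_Y(u,y_i)^p)_{2B_i}\le Cr_i^p(g^p)_{10B_i},\qquad p=1,2.$$
The case $p=2$ gives (4.1). The case $p=1$, together with (2.2) on $34B_i$, gives $d_Y(y_i,y_j)\le Cr_ia_i$ for adjacent vertices. Use minimizing geodesics on the edges. By (3.1),
$$e_i\le C\big((r_ia_i)^2+(r_ia_i)^q\big).$$
For every $\rho\in\mathcal G$, (4.9) bounds the quadratic part of (4.7):
$$\sum_i\mu(B_i)a_i^2\le C2^{-J}\int_{B_0}g^2+C_J\,\mu(B_0)(g)_{B_0}^2.\tag{4.10}$$
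If $\delta_N(n)=O(n^2)$ there is no other term, and we conclude by taking $J$ large.

In general it remains to estimate
$$S(\rho)=\sum_i\mu(B_i)r_i^{q-2}a_i^q.$$
Put $\bar g=(g^2)_{B_0}^{1/2}$, which we may assume positive, and $\lambda_j=2^{j(Q-1)/2}\bar g$. Let $B$ be a ball of radius $2^{-j}r$ that belongs to $\mathcal W_\rho$ for some $\rho\in\mathcal G$. By (4.8) and (1.1),
$$(g)_{B^*}^2\le\frac{C2^{-j}}{\mu(B)}\int_{B_0}g^2\le C\lambda_j^2.$$
Also $(g)_{B^*}\le C\mathcal Mg$ on $B$, where $\mathcal Mg$ is the local Hardy–Littlewood maximal function of $g1_{B_0}$.

This ball belongs to $\mathcal W_\rho$ only for $\rho$ in an interval of length $6\kappa2^{-j}r$. For each $j$, the balls centered in $\mathcal N_j$ have bounded overlap. Consequently
$$\frac1{|\mathcal G|}\int_{\mathcal G}S(\rho)\,d\rho\le Cr^{q-2}\int_{B_0}\sum_j2^{-j(q-1)}\min(\mathcal Mg,\lambda_j)^q\,d\mu.$$

The value (0.2) is exactly the one for which $q-1=(q-2)(Q-1)/2$. Thus $2^{-j(q-1)}=\bar g^{\,q-2}\lambda_j^{2-q}$. As in Hedberg's argument [He], we split the sum where $\lambda_j$ passes $\mathcal Mg$. Since $q>2$, both parts are geometric series:
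$$\sum_j\lambda_j^{2-q}\min(\mathcal Mg,\lambda_j)^q=\sum_{\lambda_j\le\mathcal Mg}\lambda_j^2+(\mathcal Mg)^q\sum_{\lambda_j>\mathcal Mg}\lambda_j^{2-q}\le C(\mathcal Mg)^2.$$
By the $L^2$ maximal inequality, some $\rho\in\mathcal G$ satisfies
$$S(\rho)\le C\,\Theta(x_0,2r)^{(q-2)/2}\int_{B_0}g^2.\tag{4.11}$$
Combine (4.7), (4.10) and (4.11), and choose $J$ large and $\varepsilon_\eta$ small. ∎

### 4.3 Proof of Proposition 4.2 under (II)

Here we fill the triangles with $u$ itself. Work in a chart that identifies $H$ with the horizontal distribution of a Lipschitz 1-connected Carnot group $G$. Locally $d$ is comparable to the group distance, and $\mu$ to Haar measure.

For $h\in G$ choose a geodesic $c_h$ from the identity to $h$, and write $|h|$ for its length. For $h,h'\in G$ choose a $C(|h|+|h'|)$-Lipschitz triangle $\phi_{h,h'}$ with sides $c_h$, $h\cdot c_{h^{-1}h'}$ and $c_{h'}$. The sets of admissible choices are compact by Arzelà–Ascoli and have closed graph, so the choices can be made Borel.

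Fix $\rho\in\mathcal G$. Pick $x_i\in B_i$ independently and uniformly for Haar measure. For simplices with vertices $i<j$ or $i<j<k$, define respectively
$$\phi_\sigma=x_i\cdot c_{x_i^{-1}x_j},\qquad\phi_\sigma=x_i\cdot\phi_{x_i^{-1}x_j,\;x_i^{-1}x_k}.$$
These maps agree on common faces. For each vertex $l$ of $\sigma$, the map $\phi_\sigma$ is $Cr_l$-Lipschitz with $C$ independent of $\kappa$. Its image therefore lies in $B_l^*$ once $\kappa$ is large.

Change variables from $(x_i,x_j,x_k)$ to $(x_i,\ x_i^{-1}x_j,\ x_i^{-1}x_k)$, and integrate first in $x_i$. Since Haar measure is bi-invariant, every $z\in\sigma$ and every Borel function $F\ge0$ satisfy
$$\mathbb E\,F(\phi_\sigma(z))\le C(F)_{B_l^*}.\tag{4.12}$$

Approximate $u$ in $W^{1,2}_{loc}$ by smooth $\mathbb R^\nu$-valued maps, and apply (4.12) to the errors on vertices, edges and triangles. We find that, almost surely, $u\circ\phi_\sigma\in W^{1,2}(\sigma,Y)$ for all $\sigma$, the traces are compatible, and
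$$|d(u\circ\phi_\sigma)|\le Cr_l\,g\circ\phi_\sigma.$$

Take $y_i=u(x_i)$, and on each edge take the constant speed parametrization of $u\circ\phi_\sigma$. By (2.2), the sum in (4.1) has finite expectation. Let $\ell_i$ be the sum of $\ell(\gamma_\sigma)$ over the edges and triangles containing $i$. Lemma 3.1 and (4.12) give
$$\mathbb E\,e_i\le Cr_i^2(g^2)_{B_i^*},\qquad\mathbb E\,\ell_i\le Cr_ia_i.$$
By (4.9) and Markov's inequality, there is a choice of the $x_i$ for which (4.1) holds and
$$\sum_{\text{small}}\mu(B_i)r_i^{-2}e_i\le C2^{-J}\int_{B_0}g^2,\qquad\ell_i\le C_Jr(g)_{B_0}\ \text{ for all large }B_i.$$

Choose $J$ according to $\eta$. Then choose $\varepsilon_\eta$ so small that the last bound forces $\ell_i\le\ell_0$. For large balls we then have $e_i\le C\ell_i^2$, and (4.7) yields (4.6). ∎

## 5. Partial regularity and existence

In this section we assume (I) or (II).

### 5.1 Small energy regularity

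**Lemma 5.1.** *Let $u$ be minimizing in $B=B(x,r)$ and put $\theta=\Theta(x,r)<\infty$. For $0<s\le r/2$,*
$$s\,(g)_{B(x,s)}\le C\,\frac sr\,\theta^{1/2}+C\Big(\frac rs\Big)^{Q}\theta^{3/4}.$$

*Proof.* We may assume $\theta>0$. Let $\phi$ be a component of $\pi\circ u$, and let $h$ be the $\Delta_H$-harmonic function with $\psi=\phi-h\in W_0^{1,2}(B)$. Both $h$ and $\psi$ have energy at most that of $\phi$.

Testing (2.3) with the truncation $\psi_k=\max(-k,\min(\psi,k))$ gives
$$r^2(|\nabla^H\psi_k|^2)_B\le Ck\theta.$$
The Poincaré inequality in $W^{1,2}_0(B)$ then gives $\mu(\{|\psi|\ge k\})\le C\mu(B)\theta/k$. Apply Cauchy–Schwarz separately on $\{|\psi|<k\}$ and $\{|\psi|\ge k\}$:
$$r(|\nabla^H\psi|)_B\le C(k\theta)^{1/2}+C\theta^{1/2}(\theta/k)^{1/2}.$$
With $k=\theta^{1/2}$, the right side is $C\theta^{3/4}$. By Theorem 2.1(1), $r|\nabla^Hh|\le C\theta^{1/2}$ on $B/2$. Now use (1.1). ∎

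**Theorem 5.2.** *There is $\varepsilon>0$ such that, if $u$ is minimizing in $B(x_0,2r)$ and $\Theta(x_0,2r)\le\varepsilon$, then $u$ is smooth in $B(x_0,r)$.*

*Proof.* Let $x\in B(x_0,r)$ and $\theta_j=\Theta(x,2^{-j}r)$. Then $\theta_0\le C\varepsilon$ and $\theta_j\le C2^{jQ}\theta_0$. Given $J$, if $\varepsilon$ is small enough, Proposition 4.2 with $\eta=1/2$ applies at the first $J$ scales. Together with Lemma 5.1, it gives
$$\theta_{j+1}\le\tfrac18\theta_j+C4^{-j}\theta_0+C4^{jQ}\theta_0^{3/2},\qquad 0\le j<J.$$
Hence $\theta_J\le C4^{-J}\theta_0+C_J\theta_0^{3/2}$, with $C$ independent of $J$. Choosing first $J$ and then $\varepsilon$, we obtain $\theta_J\le2^{-3J/2}\theta_0$. Iteration gives
$$\Theta(x,s)\le C\varepsilon\,(s/r)^{3/2},\qquad x\in B(x_0,r),\ 0<s\le r.\tag{5.1}$$
By (2.2) and telescoping, $u$ is locally Hölder continuous.

Let $f=\pi\circ u$. By (2.3) and (5.1), $(|\Delta_Hf|)_{B(x,s)}\le C_rs^{-1/2}$. Sum the bound of Theorem 2.1(2) over dyadic annuli. It follows that the local potential of $\Delta_Hf$ has bounded horizontal gradient. The difference between $f$ and this potential is harmonic, so $\nabla^Hf$ is locally bounded.

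If $f\in S_k^p$ for all finite $p$, with $k\ge1$, then the right side of (2.3) belongs to $S_{k-1}^p$ for all finite $p$. Theorem 2.1(3) gives $f\in S^p_{k+1}$. Thus $f$ is smooth, and so is its continuous lift $u$. ∎

### 5.2 The singular set

*Proof of Theorems A and B.* Theorem A falls under (I), and Theorem B under (II) by Example 1.1. Let $\Sigma$ be the complement of the largest open set on which $u$ is smooth, and let $K\subset\Sigma$ be compact.

By Theorem 5.2, $\Theta(x,s)>\varepsilon$ for all $x\in K$ and all small $s$. Lebesgue's differentiation theorem gives $\mu(K)=0$. Moreover,
$$s^{Q-2}\le Cs^{-2}\mu(B(x,s))\le C\varepsilon^{-1}\int_{B(x,s)}g^2.$$
By the $5r$-covering lemma, $\mathcal H^{Q-2}(K)$ is at most a fixed multiple of the energy of $u$ in an arbitrarily small neighborhood of $K$. So it vanishes.

If $Y=\widetilde N$ and $\delta_N(n)=O(n^2)$, then (4.6) holds on all small balls, with $\eta$ as small as we wish. Gehring's lemma for doubling measures [Za] says that such an inequality implies $g\in L^{2+\beta}$ near $K$, for some $\beta\in(0,1)$. By Hölder's inequality, $s^{Q-2-\beta}\le C\int_{B(x,s)}g^{2+\beta}$ for $x\in K$. The same covering argument gives $\mathcal H^{Q-2-\beta}(K)=0$. ∎

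### 5.3 Existence

*Proof of Theorem C.* Lift $\varphi$ to a map $\widetilde M\to\widetilde N$, equivariant under $\varphi_*:\pi_1(M)\to\pi_1(N)$. Let $\mathcal C$ be the set of $\varphi_*$-equivariant maps in $W^{1,2}_{loc}(\widetilde M,\widetilde N)$, with energy computed on $M$. Every smooth map homotopic to $\varphi$ has a lift in $\mathcal C$. Let $u_n\in\mathcal C$ be a minimizing sequence.

By (2.2), applied along chains of balls, and by compactness of $N$, there are deck transformations $\alpha_n$ such that $\alpha_nu_n$ is bounded in $W^{1,2}_{loc}$. A subsequence converges weakly and a.e. to a map $u$.

For each generator $\beta$ of $\pi_1(M)$ and a.e. $x$, the deck transformation $\alpha_n\varphi_*(\beta)\alpha_n^{-1}$ carries the convergent sequence $\alpha_nu_n(x)$ to the convergent sequence $\alpha_nu_n(\beta x)$. It is therefore eventually constant. Hence $\alpha_n^{-1}u\in\mathcal C$ for a fixed large $n$. By lower semicontinuity this map minimizes the energy in $\mathcal C$.

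It is minimizing on every open set that injects into $M$. So it descends to a weak solution $f$ of (2.3) with the stated regularity. Equivariance gives (1), and minimality gives (2). ∎

## 6. Minimizers without partial regularity

We now prove Theorem D. Let $k=Q-4$. In §6.1 and §6.2 we work on $\mathbb R^3$ with the fields $X_1,X_2$ of Example 1.2.

### 6.1 A vortex ring of finite energy

**Lemma 6.1.** *There exist a compact set $K\subset\{x>0\}$, a map $\vartheta\in W^{1,2}_{loc}(\mathbb R^3,S^1)$, and a family of uniformly Lipschitz horizontal loops $c_a:S^1\to K$, indexed by a Euclidean ball $V\subset\mathbb R^3$, with the following properties.*

1. *$\vartheta=1$ outside $K$, and $\vartheta$ is $C^1$ on a dense open set containing all the loops.*
2. *Each $\vartheta\circ c_a$ has degree one.*
3. *$\int_VF(c_a(s))\,da\le C\int_KF$ for every $s\in S^1$ and every Borel function $F\ge0$.*
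4. *Each point lies on $c_a$ only for a null set of parameters $a$.*

*Proof.* It suffices to construct these objects in $\mathbb H^1$ with any compact $K$. We can then translate them into $\{x>0\}$ and pull them back by $(x,y,z)\mapsto(x^k,y,z)$.

For $h\in C_c^\infty(\mathbb R)$, set
$$\zeta_h=(x-h'(y))\,|x-h'(y)|+i\,(z-h(y)).$$
This $C^1$ function vanishes exactly on a horizontal curve. Since $X_1(z-h)=0$ and $X_2(z-h)=x-h'$, we have
$$|\nabla^H\zeta_h|\le C|x-h'|\le C|\zeta_h|^{1/2}.$$
The function $(x^4+z^2)^{-1/2}$ is locally integrable in the plane. So $|\nabla^H\zeta_h|/|\zeta_h|\in L^2_{loc}$. Approximation by $\zeta_h/(|\zeta_h|^2+\epsilon)^{1/2}$ then shows that $\zeta_h/|\zeta_h|\in W^{1,2}_{loc}$.

Fix $h\not\equiv0$ and let $\vartheta=\zeta_h\overline{\zeta_0}/|\zeta_h\zeta_0|$. It equals $1$ for $y$ outside the support of $h$, and tends uniformly to $1$ as $|(x,z)|\to\infty$. For large $|(x,z)|$, write $\vartheta=e^{i\alpha}$ with $|\alpha|<1$ and cut off $\alpha$. We may thus arrange that $\vartheta=1$ outside a compact set.

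Take $y_0$ with $h(y_0)\ne0$. On a small, suitably oriented circle around the zero of $\zeta_h$ in the plane $y=y_0$, the map $\vartheta$ has degree one. Join closely spaced points of this circle by Carnot–Carathéodory geodesics. This gives a horizontal loop $c$ which avoids both zero curves and has the same degree.

Let $c_a=a\cdot c$, with $a$ in a small ball $V$ around the identity. Then (1) and (2) hold, for $K$ large enough. Property (3) is the right invariance of Lebesgue measure. For (4), note that $p$ lies on $c_a$ only if $a$ lies on the curve $p\cdot c^{-1}$. ∎

### 6.2 The boundary map

Let $P=\mathbb R^3$ if $k=1$, and $P=\{x=0\}$ if $k\ge2$. For $p\in P$ and $r>0$, let $T_{p,r}$ be dilation by $r$ followed by the translation of Example 1.2 taking $0$ to $p$. It multiplies horizontal lengths by $r$ and volumes by $r^{Q-1}$.

**Lemma 6.2.** *Under the hypothesis of Theorem D, for every $y\in Y$ and $\epsilon>0$ there are a loop $\gamma$ based at $y$, of length $L$, and a number $r\in(0,\epsilon)$ with*
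$$L^2r^{Q-3}\le\epsilon,\qquad r^{Q-2}A(\gamma)\ge1/\epsilon.$$

*Proof.* If $Y$ is not simply connected, take a noncontractible loop and a small $r$.

Otherwise (3.1) fails for $p=q$, so there are loops with $L\to\infty$ and $A(\gamma)/L^q\to\infty$. After a deck transformation and the attachment of a path of bounded length, they are based at $y$. Set $r=(\epsilon/L^2)^{1/(Q-3)}$. Then $r\to0$ and
$$r^{Q-2}A(\gamma)=\epsilon^{q/2}A(\gamma)/L^q\to\infty.\qquad∎$$

We parametrize such a loop so that $\gamma(1)=y$, its Lipschitz constant is at most $CL$, and it is locally constant off a Cantor set. To do this, compose the constant speed parametrization with the distribution function of a fixed Cantor set of positive measure.

Then $\gamma\circ\vartheta$ is locally constant on a dense open set. Indeed, on a connected open set where $\vartheta$ is continuous, either $\vartheta$ takes a value outside the Cantor set, or it is constant.

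Let $D=(-1,1)^3$. Choose open sets $O_j\subset D$, $j\ge1$, each meeting $P$, such that every neighborhood of every point of $P\cap D$ contains $O_j$ for infinitely many $j$. Starting with a constant $\varphi_0$, we define maps $\varphi_j:D\to Y$ inductively. Each will be locally constant on a dense open set and, if $k\ge2$, constant near $P$.

Given $\varphi_{j-1}$, choose $p_j\in O_j\cap P$ and a neighborhood $O_j'\subset O_j$ of $p_j$ on which $\varphi_{j-1}$ has a constant value $y_j$. Use Lemma 6.2 to choose a loop $\gamma_j$ based at $y_j$, of length $L_j$, and $r_j<1$. With $T_j=T_{p_j,r_j}$, we require that $T_jK\subset O_j'$ and that
$$L_j^2r_j^{Q-3}\le4^{-j},\qquad r_j^{Q-2}A(\gamma_j)\ge j,\tag{6.1}$$
$$\big|\{a\in V:\ T_ic_a\text{ meets }T_jK\}\big|\le2^{-j}|V|\qquad\text{for all }i<j.\tag{6.2}$$
Condition (6.2) holds for small $r_j$ by Lemma 6.1(4), since $T_jK$ shrinks to $p_j$. Define
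$$\varphi_j=\gamma_j\circ\vartheta\circ T_j^{-1}\ \text{ on }O_j',\qquad\varphi_j=\varphi_{j-1}\ \text{ elsewhere}.$$
The inductive properties persist, and $\varphi_j=\varphi_{j-1}$ outside $T_jK$. By scaling,
$$\|\varphi_j-\varphi_{j-1}\|_{W^{1,2}}^2\le CL_j^2r_j^{Q-3}\le C4^{-j}.$$
So $\varphi_j$ converges to a map $\varphi\in W^{1,2}(D,Y)$.

By (6.2), for each $j$ there is $V_j\subset V$ with $|V_j|\ge|V|/2$ such that the loops $T_jc_a$, $a\in V_j$, avoid all later modifications. Using Lemma 6.1(3) to discard null sets, we get
$$\varphi\circ T_jc_a=\gamma_j\circ\vartheta\circ c_a\qquad\text{for a.e. }a\in V_j.\tag{6.3}$$

### 6.3 Proof of Theorem D

Regard $\varphi$ as a map on $D\times(-1,1)\subset M_Q$ that is independent of $w$. Minimize $E_H$ among maps in $W^{1,2}(D\times(-1,1),Y)$ that equal $\varphi$ for $w<0$. This class contains $\varphi$. Since $\partial_w$ is horizontal, a minimizing sequence is bounded in $L^2$. Local Rellich compactness and lower semicontinuity give a minimizer $u$, which is minimizing in $\Omega=D\times(0,1)$.

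Suppose that some representative of $u$ is continuous at a point of $(P\cap D)\times(0,1)$. On a neighborhood $O\times(w_1,w_2)\subset\Omega$ of that point, $u$ takes values in a small geodesic ball centered at some $y\in Y$. Let $\chi(w)$ be a cutoff equal to $1$ near $w_1$ and to $0$ near $w_2$. Define $v$ on $O\times(-1,w_2)$ by
$$v=u\ \text{ for }w\le w_1,\qquad v=\exp_y\big(\chi(w)\exp_y^{-1}u\big)\ \text{ for }w>w_1.$$
This map has finite energy.

For each of the infinitely many $j$ with $O_j\subset O$, consider the cylinders
$$Z_a(s,w)=v(T_jc_a(s),w),\qquad(s,w)\in S^1\times(-1,w_2).$$
By Lemma 6.1(3) and smooth approximation, $Z_a\in W^{1,2}$ for a.e. $a$. At corresponding points,
$$|\partial_sZ_a|\le Cr_j|\nabla^Hv|,\qquad|\partial_wZ_a|\le|\nabla^Hv|.$$
Applying Lemma 6.1(3) again and scaling, we obtain
$$\int_V\operatorname{Area}(Z_a)\,da\le Cr_j\cdot r_j^{-(Q-1)}E_H(v).\tag{6.4}$$

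For a.e. $a\in V_j$, the cylinder $Z_a$ is constant near $w=w_2$, and by (6.3) it equals $\gamma_j\circ\vartheta\circ c_a$ for $w<0$. It therefore defines a Sobolev disc bounded by this loop. Since $\vartheta\circ c_a$ has degree one, Lemma 3.1 gives $A(\gamma_j)\le\operatorname{Area}(Z_a)$. Integrating over $V_j$ and using (6.1) and (6.4), we find
$$j\le r_j^{Q-2}A(\gamma_j)\le CE_H(v)$$
for infinitely many $j$. This is a contradiction. ∎

**Remark 6.1.** Take $Q=5$ and $Y=N=S^1$. The source is a step-2 Carnot group and the target is flat, yet the minimizer is nowhere continuous. Since $\Theta(x,r)\to0$ at almost every point, small energy regularity fails too. The smooth solutions of [Do] lift to the universal cover, whereas this minimizer has no Sobolev lift on any open set.
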